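\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\gh}{\widehat{g}}
\newcommand{\kt}{\widetilde{k}}

\begin{document}
\title[The Hang-Wang-Yan conjecture]{On the sharp integral inequality for Poisson kernels: a proof of the Hang-Wang-Yan conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Hang, Wang and Yan in all dimensions $n\geq3$. If a compact manifold with boundary has scalar flat conformal metrics and is not conformal to the ball, then one of these metrics has a larger isoperimetric ratio than the Euclidean ball. As a consequence, the conformally invariant inequality of Hardy-Littlewood-Sobolev type for the Poisson kernel always has a smooth positive maximizer. The main observation is that the global term in this problem is the mass of an asymptotically flat manifold of dimension $n+1$.
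\end{abstract}
\maketitle

\section{Introduction\label{sec1}}

The sharp constant in the Hardy-Littlewood-Sobolev inequality on $\R^{n}$ is attained (\cite{Li}), and the maximizers solve a system of two integral equations. In \cite{H}, Hang showed that nonnegative finite energy solutions of that system are smooth and radial for all admissible exponents (see \cite{GHPY,Lu} for recent work on uniqueness and classification). One motivation for \cite{H} was a companion system in which the Riesz kernel is replaced by a Poisson kernel (\cite{HWY1,HWY2}). That system makes sense on a manifold, where even the existence of a maximizer has remained open. It is the subject of this article.

Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\geq3$ with nonempty boundary, and let
\[
L_{g}=-\Delta_{g}+c_{n}R_{g},\qquad c_{n}=\frac{n-2}{4(n-1)}.
\]
We always assume that the first Dirichlet eigenvalue $\lambda_{1}(L_{g})$ is positive. This holds exactly when the conformal class $[g]$ contains a scalar flat metric. If $P(x,\xi)$ is the Poisson kernel of $L_{g}$, then
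\begin{equation}
\left\vert Pf\right\vert _{L^{\frac{2n}{n-2}}(M)}\leq\Theta_{M,g}^{\frac{n-2}{2}}\left\vert f\right\vert _{L^{\frac{2(n-1)}{n-2}}(\partial M)},\label{eq1.1}
\end{equation}
where the sharp constant is given by the conformal invariant
\[
\Theta_{M,g}=\sup\left\{  \frac{|M|_{\widetilde{g}}^{1/n}}{|\partial M|_{\widetilde{g}}^{1/(n-1)}}:\widetilde{g}\in[g],\ R_{\widetilde{g}}=0\right\}  .
\]
A suitable multiple of a positive maximizer of (\ref{eq1.1}) solves
\begin{equation}
u(x)=\int_{\partial M}P(x,\xi)f(\xi)dS(\xi),\qquad f(\xi)^{\frac{n}{n-2}}=\int_{M}P(x,\xi)u(x)^{\frac{n+2}{n-2}}dv(x).\label{eq1.2}
\end{equation}

Hang, Wang and Yan (\cite{HWY1,HWY2}) proved that for the closed Euclidean unit ball $B$ the supremum is attained by the flat metric. Thus $\Theta_{B}=\omega_{n}^{1/n}(n\omega_{n})^{-1/(n-1)}$, where $\omega_{n}=|B|$. This extends Carleman's inequality \cite{C} to higher dimensions. In \cite[theorem 1.1]{HWY2} they showed that $\Theta_{B}\leq\Theta_{M,g}<\infty$, and that $\Theta_{M,g}$ is attained by a smooth scalar flat conformal metric whenever $\Theta_{M,g}>\Theta_{B}$. They conjectured that the inequality is strict unless $(M,g)$ is conformal to the ball. This is the counterpart, for (\ref{eq1.2}), of the theorem of Aubin and Schoen (\cite{A,S1}) in the Yamabe problem.

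Jin and Xiong \cite{JX} confirmed the conjecture when $n\geq12$ and $\partial M$ has a nonumbilic point, and when $n\geq10$, $\partial M$ is umbilic and the Weyl tensor is nonzero at some boundary point. Chen, Jin and Ruan \cite{CJR} lowered these two bounds to $n\geq9$ and $n\geq7$. Gluck and Zhu \cite{GZ} treated Euclidean annuli with a small hole. As far as we know, the conjecture has not been settled in any dimension. We prove it in full.

\begin{theorem}
\label{thmmain}Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\geq3$ with nonempty boundary and $\lambda_{1}(L_{g})>0$. If $(M,g)$ is not conformally diffeomorphic to the closed Euclidean ball, then $\Theta_{M,g}>\Theta_{B}$.
\end{theorem}

\begin{corollary}
\label{cor}Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\geq3$ with nonempty boundary and $\lambda_{1}(L_{g})>0$. Then (\ref{eq1.1}) has a smooth positive maximizer, and (\ref{eq1.2}) has a smooth positive solution. Moreover, $[g]$ contains a scalar flat metric for which the solution of $-\Delta\tau=n$, $\tau|_{\partial M}=0$ has constant normal derivative.
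\end{corollary}

We test $\Theta_{M,g}$ with metrics that concentrate at a boundary point $x_{0}$ on a scale $\ep$. There are two cases.

In the first case, $g$ has a Taylor coefficient of degree $m\leq\frac{n-1}{2}$ at $x_{0}$ that cannot be removed by changing the coordinates and the conformal factor. We then gain a term of order $\ep^{2m}$, with an extra logarithm if $2m=n-1$. The test metric is corrected by means of an auxiliary vector field, an idea due to Brendle \cite{B} and used for boundary problems in \cite{BC}. The variational formulas we use are close to those of Miao and Tam \cite{MT}. This case covers a nonumbilic point for every $n\geq3$, and a boundary point with nonzero Weyl tensor for every $n\geq5$.

In the second case the leading term is global. It has order $\ep^{n-1}$, whereas the mass of an $n$-dimensional manifold enters the Yamabe problem and its boundary version \cite{E} at order $\ep^{n-2}$. We construct a scalar flat conformal metric $\gamma$ on $M\setminus\{x_{0}\}$ together with a harmonic function $W$ such that $W=0$ and $|\nabla W|=1$ on the boundary. Then $\gamma+W^{2}d\theta^{2}$ closes up along $\partial M$ to a scalar flat, asymptotically flat metric in dimension $n+1$, and its mass is the global term. Warping by a circle is a classical device for static metrics and for stable minimal hypersurfaces (see \cite{GL}). Here the freedom in the conformal factor is exactly what is needed to remove the cone singularity along $\partial M$.

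In the second case we use the positive mass theorem in dimension $n+1$, in the form stated in Section \ref{sec4}. It is classical when $n\leq6$ (\cite{SY1,S2}) or $M$ is spin (\cite{W,Ba}), and it is proved in all dimensions in \cite{SY2}.

Section \ref{sec2} contains the estimates common to both cases. Section \ref{sec3} treats the first case. In Section \ref{sec4} we treat the second case and finish the proofs.

\section{Concentration at a boundary point\label{sec2}}

In this section we reduce Theorem \ref{thmmain} to the expansion of a functional near the flat ball. We write $\delta$ for the Euclidean metric and $\nu$ for outer unit normals. The first step allows test metrics that are not scalar flat. Since $1<\frac{n}{n-1}<2$, we may fix $C_{n}$ such that
\begin{equation}
2(n-1)\omega_{n}\Big(\frac{A}{n\omega_{n}}\Big)^{\frac{n}{n-1}}\leq2A-2\omega_{n}+C_{n}(A-n\omega_{n})^{2}\quad\text{for all }A\geq0.\label{eq2.1}
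\end{equation}

\begin{proposition}
\label{propcrit}For $\gh\in[g]$, let $\tau$ solve $L_{\gh}\tau=n$, $\tau|_{\partial M}=0$, and put
\[
\mathcal{E}(\gh)=\int_{M}\big(R_{\gh}\tau-2(n-1)\big)dv_{\gh}+2|\partial M|_{\gh}-2\omega_{n}+C_{n}\big(|\partial M|_{\gh}-n\omega_{n}\big)^{2}.
\]
If $\mathcal{E}(\gh)<0$ for some $\gh\in[g]$, then $\Theta_{M,g}>\Theta_{B}$.
\end{proposition}

\begin{proof}
Let $L_{\gh}u=0$, $u|_{\partial M}=1$. Then $u>0$, and $\widetilde{g}=u^{4/(n-2)}\gh$ is scalar flat with boundary area $A=|\partial M|_{\gh}$. We have
\[
n\int_{M}(u-1)dv_{\gh}=\int_{M}\tau L_{\gh}(u-1)dv_{\gh}=-c_{n}\int_{M}R_{\gh}\tau\,dv_{\gh}.
\]
Since $u^{2n/(n-2)}\geq1+\frac{2n}{n-2}(u-1)$, it follows that
\[
2(n-1)|M|_{\widetilde{g}}\geq2(n-1)|M|_{\gh}-\int_{M}R_{\gh}\tau\,dv_{\gh}>2A-2\omega_{n}+C_{n}(A-n\omega_{n})^{2}.
\]
Now apply (\ref{eq2.1}).
\end{proof}

Fix $x_{0}\in\partial M$. We use coordinates $x=(x^{\prime},x_{n})$ centered at $x_{0}$ in which $M$ is given by $x_{n}\geq0$. Let $H$ be a symmetric $2$-tensor whose entries are homogeneous polynomials of degree $m\geq1$. We call $H$ \emph{trivial} if
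\begin{equation}
H=\Lie_{V}\delta+w\delta,\qquad V_{n}=0\text{ on }\{x_{n}=0\},\label{eq2.2}
\end{equation}
for a vector field $V$ and a function $w$ that are homogeneous polynomials of degrees $m+1$ and $m$.

\begin{proposition}
\label{propnormal}After a conformal change of $g$, there are coordinates defined for $|x|\leq1$, $x_{n}\geq0$ in which one of the following holds.

\begin{enumerate}
\item[(I)] $g=\delta+H+O(|x|^{m+1})$, where $H$ is nontrivial of degree $m$ and $1\leq m\leq\frac{n-1}{2}$.

\item[(II)] $g=\delta+O(|x|^{m})$ for an integer $m\geq\frac{n}{2}$, and $g_{an}=0$ on $\{x_{n}=0\}$ for $a<n$.
\end{enumerate}
\end{proposition}

\begin{proof}
A linear change of coordinates gives $g=\delta+O(|x|)$. Suppose $g=\delta+H+O(|x|^{m+1})$ with $H$ as in (\ref{eq2.2}). Then $\widetilde{x}=x+V(x)$ are again coordinates of the required kind near $x_{0}$, and $e^{-w}g=|d\widetilde{x}|^{2}+O(|x|^{m+1})$. By induction, either we reach (I), or we get $g=\delta+O(|x|^{m})$ with $m\geq n/2$. In the latter case the inner normal of $\partial M$ is parallel to $(b(x^{\prime}),1)$ with $b=O(|x^{\prime}|^{m})$, and the substitution $x=(\widetilde{x}^{\prime}+\widetilde{x}_{n}b(\widetilde{x}^{\prime}),\widetilde{x}_{n})$ gives (II). Finally we rescale the coordinates and the metric by constants.
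\end{proof}

From now on $g$ and $x$ are as in Proposition \ref{propnormal}. Let $G$ be the Dirichlet Green's function of $L_{g}$.

\begin{proposition}
\label{propgreen}Let $1<\kappa<n+1$, $0\leq\ep\leq1$ and $D(p)=\ep+\dist(p,x_{0})$. Then
\[
\int_{M}G(p,q)D(q)^{-\kappa}dv_{g}(q)\leq CD(p)^{2-\kappa}\quad\text{for }p\neq x_{0},
\]
with $C$ independent of $\ep$.
\end{proposition}

\begin{proof}
We have the standard bound $0\leq G(p,q)\leq C\dist(p,q)^{2-n}$. Applying the boundary gradient estimate in each variable, and using $\dist(\cdot,\partial M)\leq D$, we also get
\[
G(p,q)\leq CD(p)D(q)\dist(p,q)^{-n}.
\]
The first bound handles the region $D(p)/2\leq D(q)\leq2D(p)$, in which $\dist(p,q)\leq3D(p)$. By the second bound, the rest of the integral is at most
\[
CD(p)^{1-n}\int_{\{D\leq D(p)/2\}}D^{1-\kappa}dv_{g}+CD(p)\int_{\{D\geq2D(p)\}}D^{1-\kappa-n}dv_{g}\leq CD(p)^{2-\kappa}.\qedhere
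\]
\end{proof}

We now define the concentrating metrics. Let $M^{\prime}=M\setminus\{x_{0}\}$ and $z=x/|x|^{2}$. Fix a smooth metric $\gamma_{0}$ on $M^{\prime}$ that is conformal to $g$ and equals $|x|^{-4}g$ for $|x|\leq1$. For $\Lambda\geq1$, let $E_{\Lambda}=\{|x|\leq1/\Lambda\}\subset M$, and let $M_{\Lambda}$ be the closure of $M\setminus E_{\Lambda}$. Fix a smooth function $0\leq\chi(z)\leq1$ that vanishes for $|z|\leq1$ and equals $1$ for $|z|\geq2$. We extend it by zero outside $E_{1}$. For small $\ep>0$ put
\[
g_{\ep}=4\ep^{2}\big(1+\chi(z)(2\ep z_{n}+\ep^{2}|z|^{2})\big)^{-2}\gamma_{0}.
\]
On $E_{2}$ we have $g_{\ep}=4\ep^{2}|x+\ep e_{n}|^{-4}g$, so $g_{\ep}$ is a smooth metric on $M$.

We place the unit ball at $B=\{|y-e_{n}|\leq1\}$. The map
\[
y=\frac{2\ep(x+\ep e_{n})}{|x+\ep e_{n}|^{2}},\qquad x=\ep\Big(\frac{2y}{|y|^{2}}-e_{n}\Big),
\]
takes $\{x_{n}\geq0\}$ onto $B\setminus\{0\}$, and $|dy|^{2}=4\ep^{2}|x+\ep e_{n}|^{-4}|dx|^{2}$. Through this map we regard $E_{\Lambda}$ also as a subset of $B$, and $\chi$ also as a function on $B$. If $\ep\Lambda\leq1$, then $|y|\geq\ep\Lambda$ on $E_{\Lambda}$ and $|y|\leq2\ep\Lambda$ on $B\setminus E_{\Lambda}$. On $B$ we set
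\[
\rho=\frac{1-|y-e_{n}|^{2}}{2}=\frac{2\ep z_{n}}{|\ep z+e_{n}|^{2}},\qquad\sigma=\ep+|y|,\qquad[h]=|h|+\sigma|\nabla h|+\sigma^{2}|\nabla^{2}h|,
\]
where $h$ is a tensor, and norms and derivatives are Euclidean in $y$. On $M\setminus E_{1}$ we put $\sigma=\ep$. Then $\sigma$ is comparable to $\ep/D$ on $M$. In the coordinates $y$,
\begin{equation}
g_{\ep}=\delta+S(y)\big(g(x)-\delta\big)S(y)\quad\text{on }E_{2},\qquad S(y)=I-\frac{2y\otimes y}{|y|^{2}}.\label{eq2.3}
\end{equation}

Consider a family of smooth metrics $\gh=e^{f}g_{\ep}$ on $M$. We say it has \emph{order} $\mu$ if, uniformly in $\ep$, the function $f$ is bounded in $L^{\infty}(M)$ and in $C^{2}(M_{2},\gamma_{0})$, and
\[
\gh=\delta+h\quad\text{with}\quad[h]\leq C(\ep/\sigma)^{\mu}\quad\text{on }E_{2}.
\]
By (\ref{eq2.3}), $g_{\ep}$ has order $m$. In the rest of this section, constants depend on the family only through $\mu$ and these bounds.

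\begin{proposition}
\label{proptorsion}If $\gh$ has order $\mu\in(0,n)$, then on $M$
\[
|R_{\gh}|\leq C\ep^{\mu}\sigma^{-\mu-2},\qquad|\tau-\chi\rho|\leq C\ep^{\mu}\sigma^{1-\mu}.
\]
\end{proposition}

\begin{proof}
On $E_{2}$ we have $\Delta_{\delta}\rho=-n$ and $\rho\leq\sigma$. On $M_{2}$, the metrics $\ep^{-2}\gh$, their inverses and the functions $\chi\rho/\ep$ are bounded in $C^{2}$. This gives the first estimate, and also
\[
|L_{\gh}(\tau-\chi\rho)|\leq C\ep^{\mu}\sigma^{-\mu-1}.
\]
Write $\gh=U^{4/(n-2)}g$. Then $U$ is comparable to $(\ep/D^{2})^{(n-2)/2}$, so by conformal covariance
\[
\big|L_{g}\big(U(\tau-\chi\rho)\big)\big|\leq C\ep^{n/2}D^{\mu-n-1}.
\]
Since $\tau-\chi\rho$ vanishes on $\partial M$, Proposition \ref{propgreen} with $\kappa=n+1-\mu$ gives $|\tau-\chi\rho|\leq C\ep D^{\mu-1}$. This is the second estimate.
\end{proof}

For $\Omega=B$ or $\Omega=E_{\Lambda}$, and a metric $\widetilde{g}$ on $\Omega$, put
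\[
F_{\Omega}(\widetilde{g})=\int_{\Omega}\big(R_{\widetilde{g}}\rho-2(n-1)\big)dv_{\widetilde{g}}+2|\Omega\cap\partial B|_{\widetilde{g}}.
\]
Note that $F_{B}(\delta)=2\omega_{n}$. Let $R^{\prime}(h)=\partial_{i}\partial_{j}h_{ij}-\Delta\tr h$ be the linearized scalar curvature, let $\tr_{\partial}h=\tr h-h(\nu,\nu)$ on $\partial B$, and let
\[
J_{i}(h)=\rho(\partial_{j}h_{ij}-\partial_{i}\tr h)-h_{ij}\partial_{j}\rho+(\tr h)\partial_{i}\rho.
\]
We have $\nabla^{2}\rho=-\delta$, and $\rho=0$, $\nabla\rho=-\nu$ on $\partial B$. Hence
\[
\dv J(h)=\rho R^{\prime}(h)-(n-1)\tr h\quad\text{in }B,\qquad J(h)\cdot\nu=-\tr_{\partial}h\quad\text{on }\partial B.
\]
So the first variation of $F_{\Omega}$ at $\delta$ is the flux of $J(h)$ through $\partial\Omega\setminus\partial B$. In particular, $\delta$ is a critical point of $F_{B}$.

For a function $t\geq0$ write $I_{\Omega}(t)=\int_{\Omega}t\sigma^{-1}dy+\int_{\Omega\cap\partial B}t\,dS$. If $[h]$ is bounded and $\delta+h$ is uniformly positive definite, Taylor's formula and $\rho\leq\sigma\leq3$ give
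\begin{equation}
F_{\Omega}(\delta+h)=F_{\Omega}(\delta)+\int_{\partial\Omega\setminus\partial B}J(h)\cdot\nu\,dS+Q_{\Omega}(h,h)+O\big(I_{\Omega}([h]^{3})\big).\label{eq2.4}
\end{equation}
Here $Q_{\Omega}$ is a symmetric bilinear form, obtained by integrating local expressions independent of $\Omega$ over $\Omega$ and $\Omega\cap\partial B$. It satisfies $|Q_{\Omega}(h,k)|\leq CI_{\Omega}([h][k])$, and the same holds with $B\setminus E_{\Lambda}$ in place of $\Omega$. We will also use
\begin{equation}
I_{E_{\Lambda}}(\sigma^{-\beta})\leq C\int_{\ep\Lambda}^{3}r^{n-2-\beta}dr\qquad(\beta>0,\ \ep\Lambda\leq1).\label{eq2.5}
\end{equation}

\section{The local case\label{sec3}}

In this section we prove $\Theta_{M,g}>\Theta_{B}$ in case (I). We start with a decomposition of tensors on $B$. Let $\mathcal{D}\xi=\Lie_{\xi}\delta-\frac{2}{n}(\dv\xi)\delta$. If the vector field $\xi$ is tangent to $\partial B$, integration by parts gives
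\[
\int_{B}|\mathcal{D}\xi|^{2}=2\int_{B}|\nabla\xi|^{2}+\Big(2-\frac{4}{n}\Big)\int_{B}(\dv\xi)^{2}-2\int_{\partial B}|\xi|^{2}.
\]
So on $H^{1}$ vector fields tangent to $\partial B$, this form has a finite dimensional kernel and is coercive on the $L^{2}$ orthogonal complement of the kernel. Given a smooth symmetric $2$-tensor $k$ on $B$, let $\xi$ minimize $\int_{B}|\mathcal{D}\xi-k|^{2}$ in this complement. Then $\xi$ depends linearly on $k$. The $L^{2}$ regularity theory for coercive problems shows that $\xi$ is smooth,
\begin{equation}
|\xi|_{H^{l+1}(B)}\leq C_{l}|k|_{H^{l}(B)}\quad\text{for }l\geq0,\label{eq3.1}
\end{equation}
and that the corresponding local estimates hold up to the boundary. Put $w=\frac{1}{n}(\tr k-2\dv\xi)$ and define $T$ by
\begin{equation}
k=T+\Lie_{\xi}\delta+w\delta.\label{eq3.2}
\end{equation}
By the Euler-Lagrange equation,
\[
\tr T=0,\quad\dv T=0\quad\text{in }B,\qquad T\nu=b\nu\quad\text{on }\partial B,
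\]
for a function $b$ on $\partial B$. Let $\varphi$ be the harmonic function with boundary value $-b/n$, and put
\[
\zeta=2\varphi-w,\qquad\kt=k+\zeta\delta=T+2\varphi\delta+\Lie_{\xi}\delta.
\]

\begin{proposition}
\label{propsecond}We have $R^{\prime}(\kt)=0$, $\int_{\partial B}\tr_{\partial}\kt=0$ and
\[
Q_{B}(\kt,\kt)=-\frac{1}{4}\int_{B}\rho|\nabla T|^{2}-\frac{n-2}{4n}\int_{\partial B}b^{2}-\frac{n(n-1)(n+2)}{2}\int_{B}\varphi^{2}.
\]
\end{proposition}

\begin{proof}
A metric with determinant one has $R=-\partial_{i}\partial_{j}g^{ij}+g^{ij}\Gamma_{il}^{k}\Gamma_{jk}^{l}$. For the metric $e^{tT}$, since $\dv T=0$, these two terms are
\[
-\frac{t^{2}}{2}\partial_{l}T_{ik}\partial_{k}T_{il}\quad\text{and}\quad-\frac{t^{2}}{4}|\nabla T|^{2}+\frac{t^{2}}{2}\partial_{l}T_{ik}\partial_{k}T_{il},
\]
up to $O(t^{3})$. Also $\Delta_{e^{tT}}\varphi=-t\langle T,\nabla^{2}\varphi\rangle+O(t^{2})$. Hence the metrics
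\[
g_{(t)}=\Big(1+\frac{n-2}{2}t\varphi\Big)^{\frac{4}{n-2}}e^{tT}
\]
have scalar curvature
\[
R_{g_{(t)}}=t^{2}\Big(-\frac{1}{4}|\nabla T|^{2}+2(n-1)\langle T,\nabla^{2}\varphi\rangle\Big)+O(t^{3}).
\]
Since $\dv(T\nabla\rho)=0$, we have $\int_{\partial B}b=0$ and
\[
\int_{B}\rho\langle T,\nabla^{2}\varphi\rangle=-\int_{B}T(\nabla\rho,\nabla\varphi)=\int_{\partial B}b\varphi.
\]
The coefficient of $t^{2}$ in the volume element of $g_{(t)}$ is $\frac{n(n+2)}{4}\varphi^{2}$. Because $T\nu=b\nu$, the area element on $\partial B$ is $e^{-tb/2}(1+\frac{n-2}{2}t\varphi)^{2(n-1)/(n-2)}$. The coefficient of $t^{2}$ in $F_{B}(g_{(t)})$ is therefore
\[
-\frac{1}{4}\int_{B}\rho|\nabla T|^{2}+\int_{\partial B}\Big(\frac{b^{2}}{4}+(n-1)b\varphi+\frac{n(n-1)}{2}\varphi^{2}\Big)-\frac{n(n-1)(n+2)}{2}\int_{B}\varphi^{2}.
\]
As $\varphi=-b/n$ on $\partial B$, this is the right side of the asserted formula.

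Let $\Phi_{t}$ be the flow of $\xi$. It consists of diffeomorphisms of $B$, and $\Phi_{t}^{\ast}g_{(t)}=\delta+t\kt+O(t^{2})$. These metrics have scalar curvature $O(t^{2})$, so $R^{\prime}(\kt)=0$. For the same reason, and because $\rho\circ\Phi_{-t}=\rho+O(t)$, we have $F_{B}(\Phi_{t}^{\ast}g_{(t)})=F_{B}(g_{(t)})+O(t^{3})$. Since $\delta$ is a critical point of $F_{B}$, the coefficient of $t^{2}$ on the left is $Q_{B}(\kt,\kt)$. Finally, $\tr_{\partial}\kt$ is a constant multiple of $b$ plus a divergence on $\partial B$, so its integral vanishes.
\end{proof}

Now assume (I). We apply the construction to
\[
k=\chi\,S(y)H\Big(\frac{2y}{|y|^{2}}-e_{n}\Big)S(y).
\]
This tensor is smooth on $B$ and depends on $\ep$ only through $\chi$. It vanishes for $|y|<\ep$ and satisfies $|\nabla^{j}k|\leq C_{j}\sigma^{-m-j}$. By (\ref{eq2.3}),
\begin{equation}
[g_{\ep}-\delta-\ep^{m}k]\leq C(\ep/\sigma)^{m+1}\quad\text{on }E_{2}.\label{eq3.3}
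\end{equation}

\begin{proposition}
\label{propest}With constants independent of $\ep$, we have on $B$
\[
|\xi|\leq C\sigma^{\frac{1}{2}-m},\qquad|\nabla^{j+1}\xi|+|\nabla^{j}T|+|\nabla^{j}w|+|\nabla^{j}\varphi|\leq C_{j}\sigma^{-m-j}\quad(j\geq0).
\]
\end{proposition}

\begin{proof}
By a partition of unity, write $k=\sum_{r}k_{r}$, where $r$ runs over the powers of $2$ in $[\ep/2,4]$, $k_{r}$ is supported in $\{r/2\leq|y|\leq2r\}$, and $|\nabla^{j}k_{r}|\leq C_{j}r^{-m-j}$. Let $\xi_{r}$ be the vector field associated with $k_{r}$. By (\ref{eq3.1}),
\[
|\xi_{r}|_{L^{\frac{2n}{n-2}}(B)}\leq Cr^{\frac{n}{2}-m},\qquad|\nabla^{l+1}\xi_{r}|_{L^{2}(B)}\leq C_{l}r^{\frac{n}{2}-m-l}.
\]
The Sobolev embedding on the scale $r$ gives $|\nabla^{j}\xi_{r}|\leq C_{j}r^{1-m-j}$ on $B$ for all $j\geq0$. If $|y|\geq8r$, then $\xi_{r}$ solves the homogeneous problem within distance $|y|/2$ of $y$, and the local estimates on the scale $|y|$ give
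\[
|\nabla^{j}\xi_{r}(y)|\leq C_{j}|y|^{1-\frac{n}{2}-j}r^{\frac{n}{2}-m}.
\]
We use the first bound for $r>|y|/8$ and the second for $r\leq|y|/8$. Since $1\leq m<n/2$, summing over $r$ gives the estimates for $\xi$, and hence those for $T$ and $w$.

The maximum principle gives $|\varphi|\leq C\ep^{-m}$. In the Poisson integral for $\varphi(y)$, the boundary points $q$ with $|q|\geq|y|/2$ contribute at most $C|y|^{-m}$. On the remaining points the kernel is at most $C|y|^{1-n}$, so they too contribute at most $C|y|^{-m}$, because $m<n-1$. Thus $|\varphi|\leq C\sigma^{-m}$. The bounds on its derivatives follow from the Schauder estimates on the scale $\sigma$.
\end{proof}

\begin{proposition}
\label{proplower}There is a $c>0$ such that for all small $\ep$,
\[
\int_{B}\rho|\nabla T|^{2}\geq
\begin{cases}
c & \text{if }2m<n-1,\\
c\log(1/\ep) & \text{if }2m=n-1.
\end{cases}
\]
\end{proposition}

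\begin{proof}
For small $r$ choose $p_{r}\in\partial B$ with $|p_{r}|=r$ and $p_{r}/r\rightarrow e_{1}$ as $r\rightarrow0$. Let $A_{r}=\{y\in B:|y-p_{r}|<r/4\}$. These sets are disjoint when $r$ runs over powers of $2$. So it suffices to find $c,r_{0},K>0$ such that
\[
\int_{A_{r}}\rho|\nabla T|^{2}\geq cr^{n-1-2m}\quad\text{whenever }K\ep\leq r\leq r_{0}.
\]
If there are no such constants, there is a sequence of pairs $(\ep,r)$ along which $r$, $\ep/r$ and $r^{2m+1-n}\int_{A_{r}}\rho|\nabla T|^{2}$ all tend to $0$. The sets $A_{r}/r$ converge to the half ball $A=\{|Y-e_{1}|<1/4,\ Y_{n}\geq0\}$, and $\rho(rY)/r\rightarrow Y_{n}$. By Proposition \ref{propest}, along a subsequence
\[
r^{m}T(rY)\rightarrow T_{0},\qquad r^{m}w(rY)\rightarrow w_{0},\qquad r^{m-1}\big(\xi(rY)-\xi(p_{r})\big)\rightarrow\xi_{0},
\]
smoothly up to the boundary. For $y\in A_{r}\cap\partial B$,
\[
r^{m-1}\big|(\xi(y)-\xi(p_{r}))\cdot\nu(y)\big|=r^{m-1}\big|\xi(p_{r})\cdot(\nu(y)-\nu(p_{r}))\big|\leq Cr^{1/2}.
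\]
Hence $\xi_{0}$ is tangent to $\{Y_{n}=0\}$. The tensor $T_{0}$ is constant and has $e_{n}$ as an eigenvector. So $\xi_{1}=\xi_{0}+\frac{1}{2}T_{0}Y$ is also tangent to $\{Y_{n}=0\}$, and in the limit (\ref{eq3.2}) becomes
\[
S(Y)H\Big(\frac{2Y}{|Y|^{2}}\Big)S(Y)=\Lie_{\xi_{1}}\delta+w_{0}\delta\quad\text{on }A.
\]
The inversion $x=2Y/|Y|^{2}$ preserves the half space and has differential $2|Y|^{-2}S(Y)$. Let $V$ be the image of $\xi_{1}$ under this conformal map. Then (\ref{eq2.2}) holds near the boundary point $2e_{1}$, with $V$ and some function in place of $w$, both smooth up to the boundary. Expand this identity in Taylor series at $2e_{1}$. The part of degree $m$ of $H(2e_{1}+x)$ is $H(x)$, and each homogeneous part of $V(2e_{1}+x)$ is tangent to $\{x_{n}=0\}$. Thus $H$ is trivial, which contradicts (I).
\end{proof}

\begin{proposition}
\label{proplocal}In case (I) we have $\Theta_{M,g}>\Theta_{B}$.
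\end{proposition}

\begin{proof}
Let $\gh=\exp(\ep^{m}\chi\zeta)g_{\ep}$. By Proposition \ref{propest} and (\ref{eq3.3}), this family has order $m$. Moreover $[\kt]\leq C\sigma^{-m}$ on $B$, and on $E_{2}$
\begin{equation}
\gh=\delta+h,\qquad[h-\ep^{m}\kt]\leq C(\ep/\sigma)^{m+1}.\label{eq3.4}
\end{equation}
Put $\eta=\ep^{2m+1}\log(1/\ep)+\ep^{n-1}$. By (\ref{eq2.5}), $I_{E_{2}}((\ep/\sigma)^{2m+1})\leq C\eta$. We estimate the parts of $\mathcal{E}(\gh)$ in turn.

On $M_{2}$ we have $|R_{\gh}|\leq C\ep^{-2}$ and $|\tau|\leq C\ep$ by Proposition \ref{proptorsion}. So the integral over $M_{2}$ and the area of $\partial M\cap M_{2}$ are $O(\ep^{n-1})$.

On $E_{2}$, (\ref{eq3.4}) and $R^{\prime}(\kt)=0$ give $|R_{\gh}|\leq C\ep^{m+1}\sigma^{-m-3}$. Together with Proposition \ref{proptorsion}, this yields
\[
\int_{E_{2}}|R_{\gh}||\tau-\rho|\,dv_{\gh}\leq CI_{E_{2}}\big((\ep/\sigma)^{2m+1}\big)\leq C\eta.
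\]

Next we use (\ref{eq2.4}) with $\Omega=E_{2}$. The difference $F_{E_{2}}(\delta)-2\omega_{n}$, the flux of $J(h)$, and $\ep^{2m}Q_{B\setminus E_{2}}(\kt,\kt)$ are all $O(\ep^{n-1})$. By (\ref{eq3.4}) and $3m\geq2m+1$, we get
\[
F_{E_{2}}(\gh)=2\omega_{n}+\ep^{2m}Q_{B}(\kt,\kt)+O(\eta).
\]

Finally, since $\int_{\partial B}\tr_{\partial}\kt=0$ and $m+1\leq n-1$,
\[
\big||\partial M|_{\gh}-n\omega_{n}\big|\leq C\ep^{n-1}+C\int_{\partial B}(\ep/\sigma)^{m+1}dS\leq C\ep^{m+1}\log(1/\ep).
\]
The square of this quantity is $O(\eta)$. Adding up and using Proposition \ref{propsecond}, we obtain
\[
\mathcal{E}(\gh)\leq-\frac{\ep^{2m}}{4}\int_{B}\rho|\nabla T|^{2}+C\eta.
\]
By Proposition \ref{proplower} this is negative for small $\ep$, both when $2m<n-1$ and when $2m=n-1$. Proposition \ref{propcrit} completes the proof.
\end{proof}

\section{The mass is positive\label{sec4}}

In this section we deal with case (II), which we assume until the proof of Theorem \ref{thmmain}. Put $\mu=\frac{n}{2}-\frac{1}{4}$, so that
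\[
\frac{n-1}{2}<\mu<\min\{m,n-1\}.
\]
We use the coordinates $z$ on the end of $M^{\prime}$. We write $f=O_{\ast}(|z|^{-\beta})$ if $f$ is smooth on $M^{\prime}$ and $|\partial^{j}f|\leq C_{j}|z|^{-\beta-j}$ on the end for all $j\geq0$. Then $\gamma_{0}=\delta+O_{\ast}(|z|^{-\mu})$ on the end, and there $\partial/\partial z_{n}$ is orthogonal to the boundary.

\begin{proposition}
\label{propgamma}There are a positive function $u=1+O_{\ast}(|z|^{-\mu})$ and a function $W=z_{n}+O_{\ast}(|z|^{1-\mu})$ on $M^{\prime}$, with $W>0$ in the interior, such that $\gamma=u^{4/(n-2)}\gamma_{0}$ satisfies
\[
R_{\gamma}=0,\quad\Delta_{\gamma}W=0\quad\text{in }M^{\prime},\qquad W=0,\quad|\nabla W|_{\gamma}=1\quad\text{on }\partial M^{\prime}.
\]
\end{proposition}

\begin{proof}
Suppose $1<\beta<n+1$ and $f=O_{\ast}(|z|^{-\beta})$. Then the problem $L_{\gamma_{0}}\psi=f$, $\psi|_{\partial M^{\prime}}=0$ has a solution $\psi=O_{\ast}(|z|^{2-\beta})$. Indeed, write $\gamma_{0}=U^{4/(n-2)}g$, so that $U$ is comparable to $D^{2-n}$, where now $D=\dist(\cdot,x_{0})$. The equation becomes
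\[
L_{g}(U\psi)=U^{\frac{n+2}{n-2}}f=O(D^{\beta-n-2}).
\]
We solve it with $f$ cut off near $x_{0}$. Proposition \ref{propgreen} with $\ep=0$ and $\kappa=n+2-\beta$ gives $|\psi|\leq CD^{\beta-2}$, independently of the cutoff. The Schauder estimates allow us to remove the cutoff, and they give the bounds on the derivatives.

Using this with $\beta=\mu+1$, we correct $\chi z_{n}$ to a function $v=z_{n}+O_{\ast}(|z|^{1-\mu})$ with $L_{\gamma_{0}}v=0$ and $v|_{\partial M^{\prime}}=0$. Then $v/z_{n}\rightarrow1$ at infinity, so $v\geq0$ outside a compact set. Since $\lambda_{1}(L_{g})>0$, the maximum principle holds on compact subdomains of $M^{\prime}$. Hence $v>0$ in the interior, and by Hopf's lemma $K=|\nabla v|_{\gamma_{0}}$ is positive on $\partial M^{\prime}$. Note that $K=1+O_{\ast}(|z|^{-\mu})$ near infinity.

Take a smooth function that equals $K^{(n-2)/n}$ on $\partial M^{\prime}$ and near infinity, and correct it using $\beta=\mu+2<n+1$. We obtain $u=1+O_{\ast}(|z|^{-\mu})$ with $L_{\gamma_{0}}u=0$ and $u=K^{(n-2)/n}$ on $\partial M^{\prime}$. By the maximum principle $u>0$. Let $W=v/u$. Conformal covariance gives $R_{\gamma}=0$ and $\Delta_{\gamma}W=0$. On the boundary, $|\nabla W|_{\gamma}=u^{-n/(n-2)}K=1$.
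\end{proof}

Write $\gamma=\delta+a$ on the end, and let $\Sigma_{\Lambda}=\{|z|=\Lambda,\ z_{n}\geq0\}$. The quantity that will appear in the expansion of $\mathcal{E}$ is
\begin{align*}
\mathcal{M}(\Lambda)  & =\int_{\Sigma_{\Lambda}}\big(z_{n}(\partial_{j}a_{ij}-\partial_{i}\tr a)-a_{in}+(\tr a)\delta_{in}\big)\frac{z_{i}}{|z|}dS\\
& \quad-2\big(|\partial M\cap M_{\Lambda}|_{\gamma}-\omega_{n-1}\Lambda^{n-1}\big).
\end{align*}
We determine its sign with the following form of the positive mass theorem.

\begin{theorem}[\cite{SY1,S2,SY2}]
\label{thmpmt}Let $N$ be a smooth connected Riemannian manifold without boundary, of dimension $d\geq3$, with nonnegative scalar curvature. Assume that the complement of a relatively compact open set is isometric to $\{Z\in\R^{d}:|Z|\geq\Lambda\}$ with the metric $\psi^{4/(d-2)}\delta$, where $\psi$ is harmonic and $\psi=1+A|Z|^{2-d}+O(|Z|^{1-d})$. Then $A\geq0$.
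\end{theorem}

Orientability is not needed here. Indeed, $A<0$ leads to a metric of positive scalar curvature on the connected sum of a torus with a closed manifold (see \cite{SY2}), and one may pass to the orientation cover of this sum.

\begin{proposition}
\label{propmass}If $(M,g)$ is not conformally diffeomorphic to the ball, then $\liminf_{\Lambda\rightarrow\infty}\mathcal{M}(\Lambda)>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: adding a circle.} Choose a vector field on $M^{\prime}$ that points inward and is orthogonal to $\partial M^{\prime}$, and that equals $\partial/\partial z_{n}$ near infinity. Its flow gives collar coordinates $(q,r)$, with $q\in\partial M^{\prime}$. Let $N$ be obtained from $M^{\prime}\times(\R/2\pi\mathbb{Z})$ by collapsing each circle over $\partial M^{\prime}$ to a point. With the charts $(q,re^{i\theta})$, it is a smooth connected manifold of dimension $n+1$ without boundary. We call the image of $\partial M^{\prime}$ the axis. The manifold $N$ has one end, with coordinates $Z=(z^{\prime},z_{n}e^{i\theta})\in\R^{n+1}$, and there we write $r=z_{n}$. It is an open subset of the boundary of the product of $M$ with a disc, so it is spin if $M$ is.

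Consider $\mathbf{g}=\gamma+W^{2}d\theta^{2}$. Away from the axis it is smooth, and
\[
R_{\mathbf{g}}=R_{\gamma}-2W^{-1}\Delta_{\gamma}W=0.
\]
Near the axis and on the end,
\[
\mathbf{g}=\gamma_{ab}dq^{a}dq^{b}+\gamma_{rr}(dr^{2}+r^{2}d\theta^{2})+2\gamma_{ar}dq^{a}dr+\big((W/r)^{2}-\gamma_{rr}\big)(rd\theta)^{2}.
\]
In our charts, the forms $dr$ and $rd\theta$ are bounded and have derivatives of size $O(1/r)$. The coefficients of the last two terms vanish at $r=0$, the first by orthogonality and the second because $|\nabla W|_{\gamma}=1$ there. Hence $\mathbf{g}$ is a locally Lipschitz metric on $N$, and Proposition \ref{propgamma} gives
\begin{equation}
|\mathbf{g}-\delta|+|Z||\partial\mathbf{g}|\leq C|Z|^{-\mu}\quad\text{on the end.}\label{eq4.1}
\end{equation}

For a smooth metric $\mathbf{h}$, we have in any chart
\[
R_{\mathbf{h}}\sqrt{\det\mathbf{h}}=\partial_{i}X^{i}+X^{0},\qquad X^{i}=\sqrt{\det\mathbf{h}}\,\big(\mathbf{h}^{jk}\Gamma_{jk}^{i}-\mathbf{h}^{ij}\Gamma_{jk}^{k}\big),
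\]
where $X^{0}$ is a quadratic form in $\partial\mathbf{h}$ with coefficients depending smoothly on $\mathbf{h}$. As in \cite{LL}, this defines $R_{\mathbf{h}}dv_{\mathbf{h}}$ as a distribution when $\mathbf{h}$ is only Lipschitz:
\[
\langle R_{\mathbf{h}},f\rangle=\int(-X^{i}\partial_{i}f+X^{0}f)
\]
for $f$ supported in a chart. The axis has codimension two, so functions vanishing near it are dense in $W^{1,1}$. Therefore $R_{\mathbf{g}}=0$ as a distribution on all of $N$.

\emph{Step 2: $\mathcal{M}$ is the mass of $\mathbf{g}$.} We claim that for the metric $\mathbf{g}$,
\begin{equation}
\int_{\{|Z|=\Lambda\}}X^{i}\frac{Z_{i}}{|Z|}dS=2\pi\mathcal{M}(\Lambda)+O(\Lambda^{n-1-2\mu}).\label{eq4.2}
\end{equation}
By (\ref{eq4.1}), $X=\dv_{\delta}\mathbf{g}-\nabla\tr_{\delta}\mathbf{g}+O(|Z|^{-2\mu-1})$. Write $W=r+p$. Then $\mathbf{g}-\delta=a+s(rd\theta)^{2}$ with $rs=2p+p^{2}/r$. In cylindrical coordinates, for $1\leq i\leq n$,
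\[
r(\dv_{\delta}\mathbf{g}-\nabla\tr_{\delta}\mathbf{g})_{i}=z_{n}(\partial_{j}a_{ij}-\partial_{i}\tr a)+a_{in}-\partial_{i}(rs).
\]
Since $p/r$ and $\partial p$ are $O(|z|^{-\mu})$, the left side of (\ref{eq4.2}) equals
\[
2\pi\int_{\Sigma_{\Lambda}}\big(z_{n}(\partial_{j}a_{ij}-\partial_{i}\tr a)+a_{in}-2\partial_{i}p\big)\frac{z_{i}}{|z|}dS+O(\Lambda^{n-1-2\mu}).
\]
On the other hand, $W$ is harmonic and $\partial_{\nu}W=-1$ on $\partial M^{\prime}$. By the divergence theorem on $M_{\Lambda}$,
\begin{align*}
|\partial M\cap M_{\Lambda}|_{\gamma}  & =\int_{\Sigma_{\Lambda}}\sqrt{\det\gamma}\,\gamma^{ij}\partial_{j}W\frac{z_{i}}{|z|}dS\\
& =\omega_{n-1}\Lambda^{n-1}+\int_{\Sigma_{\Lambda}}\Big(\partial_{i}p-a_{in}+\frac{\tr a}{2}\delta_{in}\Big)\frac{z_{i}}{|z|}dS+O(\Lambda^{n-1-2\mu}).
\end{align*}
Inserting this into the definition of $\mathcal{M}(\Lambda)$ gives (\ref{eq4.2}).

\emph{Step 3: a lower bound for the mass.} We use the perturbation argument of \cite{SY1}, arranged so that Theorem \ref{thmpmt} is applied only to smooth metrics. Let $\mathbf{k}$ be a smooth symmetric $2$-tensor with compact support away from the axis. For large $\Lambda$ and small $|t|$, put
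\[
\mathbf{h}=\mathbf{g}+\chi\Big(\frac{z}{2\Lambda}\Big)(\delta-\mathbf{g})+t\mathbf{k},\qquad\vartheta=|t|+\Lambda^{\frac{n-1}{2}-\mu}.
\]
Then $\mathbf{h}$ is Euclidean for $|Z|\geq4\Lambda$, and $R_{\mathbf{h}}$ is supported in the union of $\operatorname{supp}\mathbf{k}$ and $\{2\Lambda\leq|Z|\leq4\Lambda\}$. On the first set $R_{\mathbf{h}}=O(|t|)$, and its integral is $-t\int\langle\Ric_{\mathbf{g}},\mathbf{k}\rangle dv_{\mathbf{g}}+O(t^{2})$. The total contribution of the second set is minus the flux in (\ref{eq4.2}), plus $\int_{\{|Z|>\Lambda\}}X^{0}=O(\Lambda^{n-1-2\mu})$. Hence
\begin{equation}
\langle R_{\mathbf{h}},1\rangle=-2\pi\mathcal{M}(\Lambda)-t\int_{N}\langle\Ric_{\mathbf{g}},\mathbf{k}\rangle dv_{\mathbf{g}}+O(\vartheta^{2}).\label{eq4.3}
\end{equation}
By (\ref{eq4.1}), the second set contributes at most
\[
C\Lambda^{-\mu-1}\int_{\{\Lambda\leq|Z|\leq5\Lambda\}}\big(|\nabla f|+\Lambda^{-1}|f|\big)
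\]
to $|\langle R_{\mathbf{h}},f\rangle|$. The H\"{o}lder inequality and the Sobolev inequality on $N$ now give
\begin{equation}
|\langle R_{\mathbf{h}},f\rangle|\leq C\vartheta|\nabla f|_{L^{2}(N)},\qquad|\langle R_{\mathbf{h}},f^{2}\rangle|\leq C\vartheta|\nabla f|_{L^{2}(N)}^{2}\label{eq4.4}
\end{equation}
for $f\in C_{c}^{\infty}(N)$. The constants may depend on $\mathbf{k}$, but not on $t$ or $\Lambda$.

For fixed $t$ and $\Lambda$, mollify $\mathbf{h}$ on a compact set. This gives smooth metrics, Euclidean near infinity, that converge to $\mathbf{h}$ uniformly and in $W^{1,l}$ for every $l<\infty$. The corresponding $X^{i}$ and $X^{0}$ converge locally in every $L^{l}$. On a compact set, the norm of $f^{2}$ in $W^{1,(n+1)/n}$ is bounded by a multiple of $|\nabla f|_{L^{2}(N)}^{2}$. Thus (\ref{eq4.3}) and (\ref{eq4.4}) remain true, with the constants doubled, for a close enough smooth approximation. We denote it again by $\mathbf{h}$.

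Let $\psi=1+f$, where $f$ lies in the completion of $C_{c}^{\infty}(N)$ in the norm $|\nabla f|_{L^{2}(N)}$. If $\vartheta$ is small, (\ref{eq4.4}) gives
\begin{equation}
\int_{N}\big(c_{n+1}^{-1}|\nabla\psi|^{2}+R_{\mathbf{h}}\psi^{2}\big)dv_{\mathbf{h}}\geq\langle R_{\mathbf{h}},1\rangle-C\vartheta^{2},\label{eq4.5}
\end{equation}
and the part of the left side that is quadratic in $f$ is coercive. So there is a minimizer $\psi$. It satisfies $L_{\mathbf{h}}\psi=0$ and $\psi=1+A|Z|^{1-n}+O(|Z|^{-n})$. Its negative part has compact support and vanishes by coercivity. Hence $\psi>0$ by the strong maximum principle. Theorem \ref{thmpmt}, applied to the scalar flat metric $\psi^{4/(n-1)}\mathbf{h}$, gives $A\geq0$. By integration by parts, the left side of (\ref{eq4.5}) equals $-c_{n+1}^{-1}(n-1)|S^{n}|A\leq0$. Combining this with (\ref{eq4.3}) and letting $\Lambda\rightarrow\infty$, we get
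\[
2\pi\liminf_{\Lambda\rightarrow\infty}\mathcal{M}(\Lambda)\geq-t\int_{N}\langle\Ric_{\mathbf{g}},\mathbf{k}\rangle dv_{\mathbf{g}}-Ct^{2}
\]
for all small $|t|$. The proposition follows unless $\Ric_{\mathbf{g}}=0$ away from the axis.

\emph{Step 4: rigidity.} Assume $\Ric_{\mathbf{g}}=0$ away from the axis. We show that $(M,g)$ is conformal to the ball. The warped product formulas give $\nabla^{2}W=W\Ric_{\gamma}$, so $\nabla^{2}W=0$ on $\partial M^{\prime}$. Thus the boundary is totally geodesic. In Fermi coordinates $(q,s)$ for $\gamma$ we then have
\[
\gamma=ds^{2}+\gamma|_{\partial M^{\prime}}+s^{2}\alpha(q,s),\qquad W^{2}=s^{2}+s^{4}\beta(q,s),
\]
where the tangential tensor $\alpha$ and the function $\beta$ are smooth. So $\mathbf{g}$ is of class $C^{2,1}$ in the charts $(q,se^{i\theta})$. It is Ricci flat everywhere, and hence smooth in harmonic coordinates (\cite{DK}). By (\ref{eq4.1}) it is complete and its asymptotic volume ratio is $1$. The Bishop-Gromov theorem shows that $\mathbf{g}$ is flat. Therefore $\gamma$ is flat and $\nabla^{2}W=0$. The double of $(M^{\prime},\gamma)$ is then smooth, complete and flat, with asymptotic volume ratio $1$, so it is $\R^{n}$. The reflection of the double is a Euclidean reflection. Hence there is an isometry $Y$ from $(M^{\prime},\gamma)$ onto the closed upper half space.

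The map $\Psi=2(Y+e_{n})/|Y+e_{n}|^{2}$ is a conformal diffeomorphism of $M^{\prime}$ onto $B\setminus\{0\}$. Write
\[
\Psi^{\ast}\delta=4|Y+e_{n}|^{-4}\gamma=U^{\frac{4}{n-2}}g.
\]
Since $|Y|$ is comparable to $|z|$ near infinity, $U$ lies between two positive constants. With $H_{g}$ the normalized mean curvature of $\partial M$, we have
\[
L_{g}U=0\quad\text{in }M^{\prime},\qquad\frac{2}{n-2}\partial_{\nu}U+H_{g}U=U^{\frac{n}{n-2}}\quad\text{on }\partial M^{\prime}.
\]
A point has zero capacity, so the bounded function $U$ is a weak solution on $M$. By elliptic regularity for the Neumann problem, it is smooth. Thus $\Psi^{\ast}\delta$ extends to a smooth metric on $M$. The components of $\Psi$ have bounded gradient and zero Hessian in this metric. Differentiating $\partial_{i}\partial_{j}\Psi=\Gamma_{ij}^{k}\partial_{k}\Psi$ shows that all their derivatives are bounded near $x_{0}$. Hence $\Psi$ extends to a conformal diffeomorphism of $M$ onto $B$.
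\end{proof}

\begin{proof}
[Proof of Theorem \ref{thmmain}]By Propositions \ref{propnormal} and \ref{proplocal}, we may assume (II). Let $u$ and $\gamma$ be as in Proposition \ref{propgamma}. For $\Lambda\geq2$ and $\ep\Lambda\leq1$ put
\[
\gh=\Big(1+\big(1-\chi(z/\Lambda)\big)(u-1)\Big)^{\frac{4}{n-2}}g_{\ep}.
\]
This is a smooth metric on $M$. Since $\sigma$ is comparable to $\ep|z|$ for $1\leq|z|\leq2\Lambda$, the family has order $\mu$, with bounds independent of $\Lambda$. Below, $C$ and the constants in $O(\cdot)$ are independent of $\Lambda$, while $o(\cdot)$ refers to $\ep\rightarrow0$ with $\Lambda$ fixed.

On $M_{\Lambda}$ we have $(2\ep)^{-2}\gh\rightarrow\gamma$ smoothly. Since $R_{\gamma}=0$, this gives $R_{\gh}=o(\ep^{-2})$ there. Also $\tau/\ep$ stays bounded on $M_{\Lambda}$ by Proposition \ref{proptorsion}. Hence
\[
\int_{M_{\Lambda}}\big(R_{\gh}\tau-2(n-1)\big)dv_{\gh}+2|\partial M\cap M_{\Lambda}|_{\gh}=2(2\ep)^{n-1}|\partial M\cap M_{\Lambda}|_{\gamma}+o(\ep^{n-1}).
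\]

On $E_{\Lambda}$ write $\gh=\delta+h$. Since $2\mu>n-1$, Proposition \ref{proptorsion} and (\ref{eq2.5}) give
\[
\int_{E_{\Lambda}}|R_{\gh}||\tau-\rho|\,dv_{\gh}+I_{E_{\Lambda}}([h]^{2})\leq CI_{E_{\Lambda}}\big((\ep/\sigma)^{2\mu}\big)\leq C\ep^{n-1}\Lambda^{n-1-2\mu}.
\]
This also bounds the last two terms of (\ref{eq2.4}) for $\Omega=E_{\Lambda}$. For the first two terms, note that $y/(2\ep)\rightarrow z$ and $\rho/(2\ep)\rightarrow z_{n}$ smoothly for bounded $z$. Along $\Sigma_{\Lambda}$, the components of $h$, viewed as functions of $z$, converge to those of $a$ together with their first derivatives. The outer normal of $E_{\Lambda}$ there points toward decreasing $|z|$. Therefore
\[
F_{E_{\Lambda}}(\delta)=2\omega_{n}-2(2\ep)^{n-1}\omega_{n-1}\Lambda^{n-1}+o(\ep^{n-1}),
\]
and the flux of $J(h)$ through $\partial E_{\Lambda}\setminus\partial B$ equals
\[
-(2\ep)^{n-1}\int_{\Sigma_{\Lambda}}\big(z_{n}(\partial_{j}a_{ij}-\partial_{i}\tr a)-a_{in}+(\tr a)\delta_{in}\big)\frac{z_{i}}{|z|}dS+o(\ep^{n-1}).
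\]

Finally, $|\partial M|_{\gh}-n\omega_{n}=O(\ep^{\mu})$ because $\mu<n-1$, and the square of this is $o(\ep^{n-1})$. Adding all the terms, we obtain
\[
\limsup_{\ep\rightarrow0}\,(2\ep)^{1-n}\mathcal{E}(\gh)\leq-\mathcal{M}(\Lambda)+C\Lambda^{n-1-2\mu}.
\]
By Proposition \ref{propmass}, the right side is negative for large $\Lambda$. Proposition \ref{propcrit} then gives $\Theta_{M,g}>\Theta_{B}$.
\end{proof}

\begin{proof}
[Proof of Corollary \ref{cor}]The supremum $\Theta_{M,g}$ is attained by a smooth scalar flat metric $\widetilde{g}=u^{4/(n-2)}g$. If $(M,g)$ is conformal to the ball, we take the pullback of the flat metric. Otherwise we combine Theorem \ref{thmmain} with \cite[theorem 1.1]{HWY2}. Then $f=u|_{\partial M}$ is a maximizer of (\ref{eq1.1}). It satisfies (\ref{eq1.2}) up to a positive Lagrange multiplier in the second equation. The two sides of that equation have different homogeneity, so a multiple of $(u,f)$ solves (\ref{eq1.2}).

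Now work in the metric $\widetilde{g}$, and let $\varphi$ be a smooth harmonic function. Differentiating the isoperimetric ratio of $(1+t\varphi)^{4/(n-2)}\widetilde{g}$ at $t=0$ shows that $\varphi$ has the same average over $M$ as over $\partial M$. Hence
\[
-\int_{\partial M}\varphi\,\partial_{\nu}\tau\,dS=n\int_{M}\varphi\,dv=\frac{n|M|}{|\partial M|}\int_{\partial M}\varphi\,dS.
\]
The boundary value of $\varphi$ is arbitrary, so $\partial_{\nu}\tau$ is constant.
\end{proof}

\end{document}
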